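\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}{\mathbf r}
\newcommand{\pf}{\noindent\textbf{\emph{Proof}}: }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Hydrodynamic limit for multi-species lattice gases\\ with shock data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive systems of conservation laws from stochastic lattice gases in the presence of shocks. The models are multi-species exchange processes on $N$ sites with product invariant measures, perturbed by symmetric stirring at rate $\sigma_N$. For such systems the relative entropy method has been confined to smooth solutions. Compensated compactness applies after shocks appear, but only for two conservation laws and $\sigma_N\gg\sqrt N$, and it leaves the uniqueness of the limit open.

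We prove the hydrodynamic limit toward every piecewise Lipschitz solution whose shocks are weak, do not interact, and belong to the extreme families. The number of conservation laws is arbitrary, and $\sigma_N$ may tend to infinity arbitrarily slowly. The proof carries the weighted relative entropy method with shift, used by Huang and Wang for the vanishing dissipation limit, over to the particle system. The weight becomes a mixture of entropies of marginals, and the shift becomes a jump process driven by the particles.
\end{abstract}

\section{Introduction}

We study a one-dimensional lattice gas with $d$ conserved quantities. Each site $j$ of $\T_N=\mathbb Z/N\mathbb Z$ carries a label $\omega_j$ from a set $S$ of $d+1$ species, and $\xi_j\in\R^S$ denotes the unit vector with index $\omega_j$. Let $\omega^{i,j}$ be the configuration with the labels at $i$ and $j$ exchanged, and let $(\tau_k\omega)_j=\omega_{j+k}$. In the Euler time scale the process has generator $N(L_0+\sigma L_1)$, where
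\begin{equation}\label{gen}
L_0F=\sum_{j}\sum_{r=1}^Rc_r(\tau_j\omega)\big[F(\omega^{j,j+r})-F(\omega)\big],\qquad
L_1F=\sum_j\big[F(\omega^{j,j+1})-F(\omega)\big].
\end{equation}
We assume that
\begin{equation}\label{grad}
\sum_{r=1}^R\big[c_r(\omega^{0,r})-c_r(\omega)\big]=G(\tau_1\omega)-G(\omega),
\end{equation}
where the rates $c_r\ge0$ and the function $G$ depend only on $\omega_{-R},\dots,\omega_R$. This condition makes all homogeneous product measures invariant. No attractiveness is assumed. The stirring rate $\sigma=\sigma_N$ satisfies
\begin{equation}\label{sigma}
\sigma\to\infty,\qquad \ve:=\sigma/N\to0\qquad\text{as }N\to\infty .
\end{equation}

Let $\U$ be the simplex of probability vectors on $S$. For $u\in\U$, let $\nu_u$ be the product measure with marginal $u$, and let $\hat F(u)$ be the $\nu_u$-mean of a local function $F$. The densities of the species formally obey
\begin{equation}\label{cl}
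u_t+f(u)_x=0,\quad x\in\T=\R/\mathbb Z,\qquad f(u)=\sum_{r=1}^R r\int c_r\,(\xi_0-\xi_r)\,d\nu_u .
\end{equation}
This is a hyperbolic system of $d$ independent equations, with characteristic speeds $\lambda_1\le\dots\le\lambda_d$.

Deriving a system such as \eqref{cl} from particles is a classical problem, and the main obstacle is the presence of shocks. For smooth solutions it is solved by the relative entropy method of Yau \cite{Yau}; see Olla--Varadhan--Yau \cite{OVY} for the Euler equations and T\'oth--Valk\'o \cite{TV} for lattice gases. For one conservation law and attractive dynamics, Rezakhanlou \cite{Rez} obtained the entropy solution for all times. Systems have no comparison principle in general, so that approach does not extend to them.

Fritz proposed to speed up a symmetric part of the generator, as in \eqref{gen}, and to use compensated compactness. In this way Fritz--T\'oth \cite{FT} showed, for a model with $d=2$ and $\sqrt N\ll\sigma\ll N$, that all limit points are carried by entropy solutions of the Leroux system. Related results for anharmonic chains and the isothermal $p$-system are due to Fritz \cite{F11} and Marchesani--Olla \cite{MO}. These works are the closest to ours. They allow general data, but they give subsequential limits only, and the method relies on the large supply of entropies available for two equations. To our knowledge, apart from special solvable or attractive models, convergence to a prescribed solution with shocks has remained open for systems, whatever the size of $\sigma$.

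We settle this question for weak shocks of the extreme families, in the whole range \eqref{sigma}. Fix a compact set $\mathcal K$ in the interior of $\U$ on which $\lambda_1$ and $\lambda_d$ are simple and genuinely nonlinear. A \emph{shock solution} is a weak solution $u^S:[0,T]\times\T\to\mathcal K$ of \eqref{cl} with the following two properties.

$\bullet$ There are finitely many disjoint $C^1$ curves $x=s(t)$, $0\le t\le T$, such that $u^S$ is Lipschitz up to the boundary in each region between them.

$\bullet$ Along each curve the traces $u_\pm(t)$ satisfy the Lax condition $\lambda_k(u_+)<\dot s<\lambda_k(u_-)$, with $k=1$ or $k=d$.

Let $\mu^N_t$ be the law of the process at time $t$. Let $\nu^N_t$ be the product measure with marginal $u^S(t,j/N)$ at site $j$, and let $H(\cdot|\cdot)$ denote relative entropy.

\begin{theorem}\label{thm}
Assume \eqref{grad} and \eqref{sigma}. There is $\delta_0=\delta_0(f,\mathcal K)>0$ with the following property. Let $u^S$ be a shock solution with $|u_+-u_-|\le\delta_0$ along each shock. For arbitrary initial laws put
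$$
h=\limsup_{N\to\infty}N^{-1}H(\mu^N_0|\nu^N_0).
$$
Then, with $C$ depending only on the model and on $u^S$,
\begin{equation}\label{main}
\limsup_{N\to\infty}\ \sup_{0\le t\le T}N^{-1}H(\mu^N_t|\nu^N_t)\le C\sqrt h .
\end{equation}
If $h=0$, then for every continuous function $\varphi$,
\begin{equation}\label{lln}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\E\Big|\frac1N\sum_j\varphi(j/N)\,\xi_j(t)-\int_\T\varphi(x)\,u^S(t,x)\,dx\Big|=0 .
\end{equation}
\end{theorem}

\begin{remark}
The model of \cite{FT} is the case $S=\{-1,0,1\}$, $c_1=(\omega_0-\omega_1)_+$, $G=\omega_0$. For $\rho=u_0$ and $v=u_{-1}-u_1$ it gives the Leroux system $\rho_t+(\rho v)_x=0$, $v_t+(\rho+v^2)_x=0$. More generally, any polynomial on $\U$ is the mean $\hat G$ of a symmetric function $G$ of $\omega_0,\dots,\omega_{R-1}$, for some $R$. The single rate $c_R=(G-G\circ\tau_1)_+$ then satisfies \eqref{grad}. By Lemma \ref{le-ent} below, this realizes every flux with a polynomial Godunov potential.
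\end{remark}

\begin{remark}
The Lipschitz part of $u^S$ need not be small. If $d=2$, every shock belongs to an extreme family. Since \eqref{sigma} imposes no rate, a diagonal argument gives the following statement when $h=0$: for a \emph{fixed} stirring rate $\sigma$, the left side of \eqref{main} tends to zero as $\sigma\to\infty$. We do not prove that it vanishes for fixed $\sigma$. Strong shocks, intermediate families, interactions of shocks and centered rarefaction waves are not covered either.
\end{remark}

Our starting point is the work of Huang--Wang \cite{HW} on the vanishing dissipation limit of the Navier--Stokes equations with shock data. The earlier proof of Hoff--Liu \cite{HL} relied on antiderivatives. Huang and Wang instead rescale to the shock layer and compare the solution with a viscous profile moved by a time-dependent shift. They weight the relative entropy by a monotone function of variation $\sqrt\delta$, where $\delta$ is the shock strength, and control the compressive term by a weighted Poincar\'e inequality. This is the contraction method of Kang--Vasseur \cite{KV,KV2}, which goes back to Leger \cite{Leger}. For small perturbations of general viscous systems, see Kwon--Meng--Vasseur \cite{KMV}. Since the argument uses relative entropy alone, one may hope to combine it with Yau's method. There are three difficulties.

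First, the entropy of a measure is not the integral of a density, so it cannot simply be multiplied by a weight. We write the weight as a mixture of indicator functions of intervals and take the same mixture of the entropies of the marginals. Entropies of marginals have long been used for infinite systems \cite{Holley,F90}. Here their boundary terms must be computed with sharp constants, and Lemma \ref{le-bal} does this.

Second, the shift must depend on the random configuration. We let it jump by $m$ sites at a time, with $1\ll m\ll\sigma$. Each jump then carries a bounded amount of information, which is negligible against the $m$ sites it moves.

Third, the empirical density is not known to stay near the profile. We therefore prove the contraction inequality for all perturbations, adapting the large-perturbation argument of \cite{KV}.

In the resulting balance, each replacement error is multiplied by a derivative of a test function, and these derivatives have bounded total mass. No error accumulates over the $N$ sites of the bulk. This is why $\sigma$ may grow arbitrarily slowly.

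Sect. \ref{s2} collects the facts on viscous shocks. Sect. \ref{s3} constructs the shift and deduces Theorem \ref{thm} from two a-priori estimates, which are proved in Sect. \ref{s4}.

\medskip
\noindent\textbf{Notation.} Operations such as $\log u$, $w/u$ and $B^2$ act on each component, and $p\in S$ indexes the components. For an interval $I\subset\T_N$ we write $\mu_I$ for the marginal of $\mu$ on $I$, and $H_I=H_I(\mu)=\sum\mu_I\log\mu_I$. The total variation norm is $\|\cdot\|$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in $t$.

\section{Viscous shock wave}\label{s2}

Define $\eta(u)=u\cdot\log u$ and $q(u)=f(u)\cdot\log u-\hat G(u)$. The first lemma is the Onsager relation of \cite{TV}.

\begin{lemma}\label{le-ent}
In the interior of $\U$ we have $d\hat G=f\cdot d\log u$ and $dq=\log u\cdot df$. Hence $f'(u)$ is self-adjoint for the scalar product $\eta''(u)(v,w)=\sum_pv_pw_p/u_p$ on the tangent space of $\U$. The function $q$ is continuous on $\U$.
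\end{lemma}

\pf Multiply \eqref{grad} by $\sum_{|j|\le R+1}j(\xi_j-u)$ and integrate against $\nu_u$. The left side gives $f(u)$. The right side gives $\int G\sum_{|j|\le R}(\xi_j-u)\,d\nu_u$, whose product with $d\log u$ is $d\hat G$. The formula for $dq$ follows, and the closedness of $\log u\cdot df$ is the stated symmetry. Finally, the polynomial $f_p$ vanishes when $u_p=0$, so $f_p\log u_p$ is continuous.\eop

The relative quantities are
$$
\eta(u|\bar u)=u\cdot\log(u/\bar u),\qquad f(u|\bar u)=f(u)-f(\bar u)-f'(\bar u)(u-\bar u),
$$
$$
q(u;\bar u)=q(u)-q(\bar u)-\log\bar u\cdot\big(f(u)-f(\bar u)\big).
$$
For $\bar u$ in a compact subset of the interior and for all $u\in\U$, they are Lipschitz in $\bar u$ and satisfy
\begin{equation}\label{quad}
c|u-\bar u|^2\le\eta(u|\bar u),\qquad \eta(u|\bar u)+|q(u;\bar u)|+|f(u|\bar u)|\le C|u-\bar u|^2 .
\end{equation}

It suffices to describe $1$-shocks. Reflection in $x$ preserves the class of models and exchanges the two extreme families. For a $1$-shock $(u_-,u_+)$ in $\mathcal K$ with speed $\dot s$, put $\delta=\frac12(\lambda_1(u_-)-\lambda_1(u_+))$. Let $\br$ be the first eigenvector of $f'(u_-)$, normalized by $\nabla\lambda_1\cdot\br=1$. The next lemma is standard \cite{MP,KMV}.

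\begin{lemma}\label{le-prof}
If the shock is weak, the equation $U'=f(U)-f(u_-)-\dot s(U-u_-)$ has a solution with $U(\pm\infty)=u_\pm$. There is an increasing function $\zeta:\R\to(0,1)$ with $\zeta(0)=\frac12$ such that
\begin{equation}\label{prof}
\zeta'=\delta\zeta(1-\zeta)(1+O(\delta)),\qquad|\zeta''|\le C\delta\zeta',\qquad U'=-2\delta\zeta'\big(\br+O(\delta)\big).
\end{equation}
The functions $U$ and $\zeta$ are of class $C^4$ in $y$ and in the parameters $(u_-,\dot s)$. Together with these derivatives, they approach their limits exponentially as $y\to\pm\infty$, locally uniformly in the parameters.
\end{lemma}

\pf Regard $(u_-,\dot s)$ as parameters. The center manifold is a curve $u=u_-+\varsigma\br+\psi(\varsigma)$ of any prescribed finite smoothness in all variables. It contains both equilibria, and $\psi(0)=0$, $\psi'=O(\delta)$ between them. The reduced equation $\varsigma'=\phi(\varsigma)$ has $\phi''=1+O(\delta)$, with zeros at $0$ and at $\varsigma_+=-2\delta+O(\delta^2)$. Hence $\phi=\frac12\varsigma(\varsigma-\varsigma_+)(1+O(\delta))$. Put $\zeta=\varsigma/\varsigma_+$. Both zeros are simple, which gives the last statement.\eop

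We also need the nonlinear form of the weighted Poincar\'e inequality used in \cite{HW}.

\begin{lemma}[{\cite[Proposition 3.3]{KV}}]\label{le-KV}
For every $C_1>0$ and all sufficiently small $\theta>0$ the following holds. If $\int_0^1W^2\le C_1$ and $\int_0^1z(1-z)|W'|^2<\infty$, then
$$
(1+\theta)\int_0^1W^2+\frac23\int_0^1W^3+\theta\int_0^1|W|^3\le(1-\theta)\int_0^1z(1-z)|W'|^2+\frac1\theta\Big(\int_0^1W^2+2\int_0^1W\Big)^2 .
$$
\end{lemma}

\section{Proof of the main result}\label{s3}

We may assume that $\mu_0^N$ is strictly positive, by mixing it with the uniform measure with weight $e^{-N}$. All laws below are then strictly positive.

Put $m=\lceil\sigma^{3/4}\rceil$, so that $m/\sigma\to0$ and $\sigma^2/m^3\to0$. Let $\varrho$ be a smooth even probability density supported in $[-1,1]$, and let $\varrho_N(x)=\frac Nm\varrho(Nx/m)$. Let $\xi^N$ be the step function equal to $\xi_j$ for $|Nx-j|<\frac12$. The empirical density is
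$$
u^N=\varrho_N*\xi^N:\T\to\U .
$$
An exchange of two neighboring labels changes $u^N$ by $O(m^{-2})$ and $\ve u^N_x$ by $O(\sigma m^{-3})$, uniformly in $x$.

\subsection{Construction of the shift}

Choose finitely many $C^1$ curves $s_i(t)$, including all the shocks, and radii $\rho_i<1/20$, with two properties:

$\bullet$ the band $|x-s_i(t)|\le6\rho_i$ meets no shock other than $s_i$ itself;

$\bullet$ the narrower bands $|x-s_i(t)|\le\rho_i$ cover $[0,T]\times\T$.

\noindent To do so, give the shocks a small common radius $\rho$. Between consecutive shocks $s<\tilde s$, add many convex combinations of $s+\rho$ and $\tilde s-\rho$, each with radius $\rho/10$.

Fix one band and drop its index. Suppose that $s$ is a $1$-shock. Let $U(t,y)$, $\zeta(t,y)$ and $\delta(t)$ be given by Lemma \ref{le-prof}. They are Lipschitz in $t$, and $\delta(t)$ is bounded below. Define the weight
$$
A=1-\sqrt\delta\,\zeta .
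$$
For a function $u:\R\to\U$ put
\begin{equation}\label{Y}
Y(u)=\int_\R\Big[-A'\eta(u|U)+A(\log U)'\cdot(u-U)\Big]dy .
\end{equation}
Fix $K\ge1$, which will tend to infinity at the end. For a function $u(x)$, let $u_K(y)=u(\ve y)$ for $|y|\le K$, extended by constants outside. Set
\begin{equation}\label{V}
V(t,\omega)=-2M\,Y(u^N_K),\qquad \mathcal V=\dot s+V,
\end{equation}
where $M$ is the constant of Lemma \ref{le-con} below, maximized over $t$. If $s$ is not a shock, set $U=u^S(t,s(t))$, $A=1$ and $V=0$.

The function $\mathcal V$ is bounded independently of $N$ and $K$. Since $\eta$ is H\"older continuous of every order less than one, an exchange of neighbors changes $\mathcal V$ by $O(m^{-3/2})$.

The frame position $Z(t)\in N^{-1}\mathbb Z$ starts at the lattice point nearest to $s(0)$. It jumps by $\pm m/N$ at rate $\frac Nm\gamma_\pm$, where
$$
\gamma_\pm=\gamma_0\pm\tfrac12\mathcal V(t,\tau_{NZ}\omega)
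$$
and the constant $\gamma_0$ is chosen so that $\gamma_\pm\ge1$. The jumps do not affect the particles. The frames of all bands are constructed over the same particle process, with independent clocks. The shift is $X=Z-s$. The process $X-\int_0^tV$ is a martingale with second moment $O(m/N)$, so
\begin{equation}\label{X}
\E X(t)^2\le2T\int_0^t\E V^2\,dt'+o(1).
\end{equation}

\subsection{Reformulation of the problem}

In the frame of a band we compare
$$
u(t,x)=u^N(t,Z(t)+x)\qquad\text{with}\qquad u^\circ(t,x)=u^S(t,s(t)+x).
$$

\begin{proposition}[A-priori estimate]\label{pr-1}
If $\delta_0$ is small, there are $C,c>0$, independent of $K$, such that in every band and for $t\le T$,
$$
\E\int_{|x|\le2\rho}|u-u^\circ|^2(t)\,dx+\int_0^t\E V^2\,dt'
\le C\int_0^t\E\int_{|x|\le5\rho}|u-u^\circ|^2\,dx\,dt'+Ch+Ce^{-cK}+o(1).
$$
\end{proposition}

\begin{proposition}\label{pr-2}
The function $t\mapsto H_{\T_N}(\mu^N_t)$ is nonincreasing, and
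$$
\int_0^T\Big|N^{-1}H_{\T_N}(\mu_t^N)-\E\int_\T\eta(u^N)\,dx\Big|\,dt\to0 .
$$
\end{proposition}

Both propositions are proved in Sect. \ref{s4}.

\medskip\noindent\textbf{\emph{Proof of Theorem \ref{thm}}}: Restore the index of the bands and put
$$
\mathcal Q(t)=\sum_i\E\Big[\int_{|x|\le2\rho_i}|u_i-u_i^\circ|^2dx+X_i^2\Big].
$$
The event $\max_i|X_i|\le\frac14\min_i\rho_i$ fails with probability at most $C\mathcal Q$. Suppose that it holds, and let $2\rho_j\le|x|\le5\rho_j$. The point $s_j+x$ is at distance at least $\rho_j$ from all shocks, and it equals $s_i+x'$ for some $i$ and some $|x'|\le\rho_i$. Put $x''=x'+X_j-X_i$. Then $|x''|\le2\rho_i$, and
$$
u_j(x)=u_i(x''),\qquad|u_j^\circ(x)-u_i^\circ(x'')|\le C|X_j-X_i| .
$$
Hence $\E\int_{|x|\le5\rho_j}|u_j-u^\circ_j|^2dx\le C\mathcal Q$ for every $j$. Proposition \ref{pr-1}, \eqref{X} and Gronwall's inequality now give
$$
\limsup_{N}\sup_t\mathcal Q(t)\le C(h+e^{-cK}).
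$$

On the same event the intervals $|x-Z_i|\le2\rho_i$ cover $\T$. Moreover $\int|u^S(t,x-X_i)-u^S(t,x)|^2dx\le C|X_i|$. Since $h$ is bounded in terms of $\mathcal K$, letting $K\to\infty$ yields
\begin{equation}\label{L2}
\limsup_N\sup_t\E\int_\T|u^N-u^S|^2dx\le C\sqrt h .
\end{equation}
This proves \eqref{lln}.

For \eqref{main}, write
$$
N^{-1}H(\mu^N_t|\nu^N_t)=N^{-1}H_{\T_N}(\mu^N_t)-P_N(t)+o(1),\qquad P_N(t)=\E\int u^N\cdot\log u^S\,dx .
$$
The functions $P_N$ are equicontinuous. Indeed, $t\mapsto\log u^S(t)$ is continuous in $L^1$, and \eqref{gen} gives $|\frac d{dt}\E\int\varphi\cdot u^N|\le C_\varphi$ for smooth $\varphi$. Let $\gamma(\kappa)$ be their common modulus of continuity. For $t\ge\kappa$, Proposition \ref{pr-2} gives
$$
N^{-1}H(\mu^N_t|\nu^N_t)\le\frac1\kappa\int_{t-\kappa}^t\E\int_\T\eta(u^N|u^S)\,dx\,dt'+\gamma(\kappa)+o(1).
$$
For $t<\kappa$, monotonicity bounds the left side by $h+\gamma(\kappa)+o(1)$. Apply \eqref{quad} and \eqref{L2}, and let $\kappa\to0$.\eop

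\section{A-priori estimates}\label{s4}

\subsection{Local equilibrium}

For a probability measure $\mu$ on configurations, let $\mu^j$ be its image under the exchange of the sites $j$ and $j+1$. Put $u_z=u^N(z/N)$ and
$$
\mathcal I_j(\mu)=H(\mu|\mu^j),\qquad\Theta_z=\Theta_z(\mu)=m^{-1/2}+\sum_{|j-z|\le5m}\|\mu-\mu^j\| .
$$
Part (i) of the next lemma is a version of the block estimates of \cite{GPV}. Parts (ii) and (iii) extend it to conditional laws.

\begin{lemma}\label{le-loc}
Let $\E$ denote expectation with respect to an arbitrary $\mu$.

{\rm(i)} Let $F$ be a local function. Let $|k_j|\le C/m$, with $k_j=0$ for $|j-z|>3m$. Then
$$
\E\Big|\sum_jk_j\big(F\circ\tau_j-\hat F(u_z)\big)\Big|\le C\sqrt{\Theta_z}.
$$

{\rm(ii)} Fix $n$. Let $I$ be an interval with $2m\le|I|\le N-2m$ whose right endpoint is at bounded distance from $z$. Let $P$ be the conditional law of the next $n$ sites given $\omega_I$. Let $\Phi$ be upper semicontinuous and bounded above on the set of laws on $S^n$, and suppose that $u\mapsto\Phi(\nu_u)$ is continuous on $\U$. Then for every $\gamma>0$,
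$$
\E\,\Phi(P)\le\E\,\Phi(\nu_{u_z})+\gamma+C_\gamma\sqrt{\Theta_z}.
$$

{\rm(iii)} If $2m<z-y<N-2m$, then for every $\gamma>0$,
$$
\big|H_{[y,z]}-H_{[y,z-1]}-\E\,\eta(u_z)\big|\le\gamma+C_\gamma\sqrt{\Theta_z}.
$$
Statements {\rm(ii)} and {\rm(iii)} also hold with left and right exchanged.
\end{lemma}

\pf A transposition of two sites in the window $|j-z|\le4m$ is a product of neighboring exchanges in which each bond occurs at most twice. It therefore moves $\mu$ by at most $2\Theta_z$ in total variation. Also, any ordered set of $n$ sites can be carried to any other by at most $n$ transpositions within their union.

(i) Since $\hat F$ is a polynomial, the square of the sum is a linear combination of bounded functions of boundedly many sites of the window, and the coefficients have bounded total mass. Replacing $\mu$ by its average over all permutations of the window therefore changes the expectation of the square by $O(\Theta_z)$. Under the averaged measure, condition on the vector $v$ of frequencies of the species in the window. Any bounded number of sites then has law $\nu_v$, up to an error $O(1/m)$. Under $\nu_v$ the expectation of the square is $O(1/m)$.

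(ii) Let $F$ be the indicator that a given word occupies the $n$ sites after $I$. For $0\le i<m$, the functions $F$ and $F\circ\tau_i$ differ by at most $n$ transpositions outside $I$. Hence
$$
\E\Big|P(F)-\E\Big[\frac1m\sum_{0\le i<m}F\circ\tau_i\,\Big|\,\omega_I\Big]\Big|\le C\Theta_z .
$$
By (i), this forward average is within $C\sqrt{\Theta_z}$ of $\hat F(u_z)$ in $L^1$. So is the backward average $\frac1m\sum_{0\le i<m}F\circ\tau_{-n-i}$, which is a function of $\omega_I$. It follows that $\E\|P-\nu_{u_z}\|\le C\sqrt{\Theta_z}$. By compactness and upper semicontinuity,
$$
\Phi(P)\le\Phi(\nu_u)+\gamma+C_\gamma\|P-\nu_u\|\qquad\text{for all }P\text{ and }u .
$$
This proves (ii).

(iii) Apply (ii) with $n=1$ and $\Phi=\pm\eta$.\eop

Now fix a band, and let $\mu=\mu_t$ be the law of the configuration $\tau_{NZ}\omega$ seen from its frame. This configuration is a Markov process with generator
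\begin{equation}\label{env}
\mathcal L=N(L_0+\sigma L_1+L_2),\qquad L_2F=\frac1m\sum_\pm\gamma_\pm\big[F(\tau_{\pm m}\omega)-F(\omega)\big].
\end{equation}
Its empirical density is the function $u$ of Sect. \ref{s3}. For every interval $I$,
\begin{equation}\label{dH}
\frac d{dt}\,N^{-1}H_I=\E\big[(L_0+\sigma L_1+L_2)\log\mu_I\big].
\end{equation}
Let $\mu^\pm=\gamma_\pm\mu/\E\gamma_\pm$. The bounds on $\mathcal V$ show that $\Theta_z(\mu^\pm)\le C\Theta_z(\mu)$.

\begin{lemma}\label{le-prod}
We have $\sigma\int_0^T\sum_j\mathcal I_j(\mu_t)\,dt\le C$. Moreover, if $0\le k_z(t)\le C/\sigma$ and $\sum_zk_z\le C$, then
\begin{equation}\label{negl}
\int_0^T\sum_zk_z\sqrt{\Theta_z(\mu_t)}\,dt\to0 .
\end{equation}
The same holds for the process without a frame.
\end{lemma}

\pf We record two inequalities for a general interval $I$. Suppose that $[j-R-1,j+R+1]\subset I$. Using $\log x\le x-1$ and then \eqref{grad}, we get
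\begin{equation}\label{bulk}
\sum_r\E\Big[c_r(\tau_j\omega)\log\frac{\mu_I(\omega^{j,j+r})}{\mu_I(\omega)}\Big]\le\E\big[G\circ\tau_{j+1}-G\circ\tau_j\big].
\end{equation}
Next, Gibbs' inequality bounds the $\mu^\pm$-mean of $\log\mu_I(\tau_{\pm m}\omega)$ above by $H_{I\pm m}(\mu^\pm)$. Since $\mu^\pm_I\le C\mu_I$, the $\mu^\pm$-mean of $\log\mu_I$ is at least $H_I(\mu^\pm)-C$. Thus
\begin{equation}\label{jump}
\E[L_2\log\mu_I]\le\frac1m\sum_\pm\E[\gamma_\pm]\big(H_{I\pm m}(\mu^\pm)-H_I(\mu^\pm)\big)+\frac Cm .
\end{equation}

For $I=\T_N$ these inequalities and \eqref{dH} give
$$
\frac d{dt}N^{-1}H_{\T_N}\le-\sigma\sum_j\mathcal I_j+\frac Cm ,
$$
and the last term is absent when there is no frame. As $|H_{\T_N}|\le CN$, the first claim follows. By the Pinsker and Cauchy--Schwarz inequalities,
$$
\sum_zk_z\Theta_z\le Cm^{-1/2}+Cm\sigma^{-1/2}\Big(\sum_j\mathcal I_j\Big)^{1/2}.
$$
The time integral of the right side is $O(m^{-1/2}+m/\sigma)$. This implies \eqref{negl}.\eop

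We call an error \emph{negligible} if its absolute value has time integral $o(1)$. By \eqref{negl}, the errors in Lemma \ref{le-loc}, for $\mu$ or for $\mu^\pm$, are negligible when summed against coefficients $k_z$ as above. Here one lets $N\to\infty$ first and then $\gamma\to0$.

\medskip\noindent\textbf{\emph{Proof of Proposition \ref{pr-2}}}: Monotonicity was shown in the last proof. Write $H_{\T_N}$ as the sum of the increments $H_{[1,z]}-H_{[1,z-1]}$. They are bounded, and Lemma \ref{le-loc}(iii) applies to all but $O(m)$ of them. Use \eqref{negl} with $k_z=1/N$.\eop

\subsection{Relative entropy method}

We first localize the weight. Take smooth monotone cutoff functions $a^-$, $\vartheta$ and $\varphi$ as follows:

$\bullet$ $a^-$ increases from $0$ to $1$ on $[-5\rho,-4\rho]$;

$\bullet$ $\vartheta$ increases from $0$ to $1$ on $[-3\rho,-2\rho]$;

$\bullet$ $\varphi$ decreases from $1$ to $0$ on $[4\rho,5\rho]$.

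\noindent Put
$$
a^+(t,x)=\varphi(x)\big[1-\vartheta(x)\big(1-A(t,x/\ve)\big)\big],\qquad a=a^-a^+ .
$$
Then $a^+$ is nonincreasing and equals $1$ for $x\le-3\rho$. For $|x|\le2\rho$ we have $a=A(t,x/\ve)\ge\frac12$. The functions $\psi=a^\pm,a$ satisfy
\begin{equation}\label{class}
|\psi|+|\psi_t|+\ve|\psi_{tx}|\le C,\qquad|\partial_x^k\psi|\le C\ve^{-k},\qquad\int|\partial_x^k\psi|\,dx\le C\ve^{1-k}\quad(k=1,2,3).
\end{equation}
Write $a^\pm_j=a^\pm(t,j/N)$. The sequences $\pi^-_y=a^-_y-a^-_{y-1}$ and $\pi^+_z=a^+_z-a^+_{z+1}$ are probability weights bounded by $C/\sigma$. Their supports are at distance of order $N$, and
$$
a(t,j/N)=\sum_{y,z}\pi^-_y\pi^+_z\,\mathbf 1_{[y,z]}(j).
$$
We therefore define the weighted entropy by
\begin{equation}\label{Hw}
\mathcal H(t)=\frac1N\sum_{y,z}\pi^-_y\pi^+_z\,H_{[y,z]}(\mu_t).
\end{equation}

\begin{lemma}\label{le-bal}
For every $t$,
\begin{equation}\label{low}
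\mathcal H(t)\ge\E\int a\,\eta(u)\,dx-o(1).
\end{equation}
Let $B=\mathsf B(t,x,u(x),\ve u_x(x))\in\R^S$. Suppose that $|\mathsf B|$ and the Lipschitz constant of $\mathsf B$ in its last two arguments are at most $\theta(x)$, where $\theta\le C$ and $\int\theta\,dx\le C\ve$. Then, up to a negligible error,
\begin{equation}\label{bal}
\frac{d\mathcal H}{dt}\le\E\int\Big[(a_t-\mathcal Va_x+\ve a_{xx})\eta(u)+a_xq(u)-a\big(2B\cdot u_x-\ve^{-1}B^2\cdot u\big)\Big]dx .
\end{equation}
\end{lemma}

\pf \emph{Lower bound.} Split $I$ into blocks $J$ of length about $\sqrt m$, and let $v_J$ be the vector of frequencies in $J$. There are at most $(|J|+1)^{d+1}$ possible vectors, and each is realized by at most $e^{-|J|\eta(v_J)}$ words. By subadditivity of the Shannon entropy,
$$
H_I\ge\sum_J\big(|J|\,\E\eta(v_J)-C\log m\big).
$$
Away from the ends of $I$, the function $u$ is within $O(m^{-1/2})$ of the mollification of the step function with values $v_J$. By convexity and uniform continuity of $\eta$, we get $N^{-1}H_I\ge\E\int_{I/N}\eta(u)\,dx-o(1)$, uniformly in $I$. This proves \eqref{low}.

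For \eqref{bal} we use \eqref{dH} with $I=[y,z]$, and we put $h_z=H_{[y,z]}-H_{[y,z-1]}$. Below, sums are replaced by integrals and the weights are shifted by $O(m)$ sites. By \eqref{class} and the uniform continuity of $\eta$ and $q$, each such step costs $o(1)$.

\medskip$\bullet$ \textbf{Time dependence of the weight.} Summation by parts gives $N^{-1}\sum_{y,z}\pi^-_y(\partial_ta^+_z)h_z$. By Lemma \ref{le-loc}(iii), this equals $\E\int a_t\eta(u)\,dx$ up to a negligible error.

\medskip$\bullet$ \textbf{The drift $L_0$.} The terms with $y+R+1\le j\le z-R-1$ are bounded by \eqref{bulk}. Their sum is at most $\E[G\circ\tau_{z-R}-G\circ\tau_{y+R+1}]$.

Consider the right end. Let $P$ be the conditional law of the sites in $[z-2R,z+R]$ given those in $[y,z-2R-1]$. Let $P'$ be its marginal on $[z-2R,z]$. The terms with $z-R\le j\le z$, together with $\E[G\circ\tau_{z-R}]$, add up to $\E\Phi(P)$, where
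$$
\Phi(P)=\sum_\omega P(\omega)\Big[G(\tau_{z-R}\omega)+\sum_{j=z-R}^z\sum_rc_r(\tau_j\omega)\log\frac{P'(\omega^{j,j+r})}{P'(\omega)}\Big].
$$
Each term $P(\omega)\log P'(\omega)$ is continuous in $P$, because $P(\omega)\le P'(\omega)$. Each term $P(\omega)\log P'(\omega^{j,j+r})$ is nonpositive and upper semicontinuous. So $\Phi$ is upper semicontinuous and bounded above.

At $P=\nu_u$ the logarithm equals $\log u\cdot(\xi_{j+r}-\xi_j)$ if $j+r>z$, and it vanishes otherwise. Hence
$$
\Phi(\nu_u)=\hat G(u)-\log u\cdot f(u)=-q(u).
$$
The same computation at the left end gives $+q(u)$. By Lemma \ref{le-loc}(ii), the contribution of $L_0$ is at most $\E\int a_xq(u)\,dx$, up to a negligible error.

\medskip$\bullet$ \textbf{The shift $L_2$.} In \eqref{jump} we pass from $I$ to $I\pm m$ by adding $m$ sites at one end and then removing $m$ sites at the other, one at a time. Apply Lemma \ref{le-loc}(iii) to $\mu^\pm$ at each step. Up to a negligible error, the contribution of $L_2$ is at most
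$$
\sum_\pm\mp\,\E\Big[\gamma_\pm\int a_x\eta(u)\,dx\Big]=-\E\Big[\mathcal V\int a_x\eta(u)\,dx\Big].
$$

$\bullet$ \textbf{Stirring across the ends of $I$.} Gibbs' inequality and strong subadditivity give
$$
\E\log\mu_I(\omega^{z,z+1})\le H_{[y,z-1]\cup\{z+1\}}\le H_{[y,z+1]}-H_{[y,z]}+H_{[y,z-1]} .
$$
So the bond $(z,z+1)$ contributes at most $\sigma(h_{z+1}-h_z)$. Summing by parts in $z$, we obtain
$$
\sigma\sum_{y,z}\pi_y^-\,(a^+_{z+1}-2a^+_z+a^+_{z-1})\,h_z .
$$
By \eqref{class}, the absolute values of the coefficients are admissible in \eqref{negl}. The left end is treated in the same way. By Lemma \ref{le-loc}(iii), the two ends together give $\E\int\ve a_{xx}\eta(u)\,dx$, up to a negligible error.

\medskip$\bullet$ \textbf{Stirring inside $I$.} These bonds contribute $-\sigma\sum_{y\le j<z}\mathcal I_j(\mu_I)$. For any function $\phi_j$ of $\omega_I$, the variational formula for relative entropy gives
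\begin{equation}\label{var}
\mathcal I_j(\mu_I)\ge\E\big[\phi_j(\omega)+1-e^{\phi_j(\omega^{j,j+1})}\big].
\end{equation}
Let $I^\circ=N^{-1}[y+2m,z-2m]$ and $\varrho_j(x)=\varrho_N(x-(j+\frac12)/N)$. Then $u_x=\sum_j\varrho_j\,(\xi_{j+1}-\xi_j)$. Choose
$$
\phi_j=\frac1\sigma\Big(\int_{I^\circ}\varrho_jB\,dx\Big)\cdot(\xi_{j+1}-\xi_j).
$$
This is a function of $\omega_I$, and it vanishes unless $y\le j<z$.

Put $\theta_j=\int\varrho_j\theta\,dx$, so that $\theta_j\le C$ and $\sum_j\theta_j\le C\sigma$. Then
$$
|\phi_j|\le C\theta_j/\sigma,\qquad\phi_j(\omega^{j,j+1})=-\phi_j(\omega)+O(\theta_jm^{-3}).
$$
Expanding the exponential in \eqref{var}, we find
$$
\sigma\sum_j\mathcal I_j(\mu_I)\ge\E\Big[\sigma\sum_j\big(2\phi_j-\tfrac12\phi_j^2\big)\Big]-C\big(\sigma^2m^{-3}+\sigma^{-1}\big).
$$
Here $\sigma\sum_j\phi_j=\int_{I^\circ}B\cdot u_x\,dx$. By Jensen's inequality,
$$
\frac\sigma2\sum_j\phi_j^2\le\frac1{2\ve}\int_{I^\circ}\frac1N\sum_j\varrho_j(x)\big(B(x)\cdot(\xi_{j+1}-\xi_j)\big)^2dx .
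$$
Apply Lemma \ref{le-loc}(i) to the entries of the matrix $(\xi_{j+1}-\xi_j)^{\otimes2}$. It replaces the inner average by $2B^2\cdot u-2(B\cdot u)^2$, which is at most $2B^2\cdot u$. The error is negligible, because $\theta/\ve$ has bounded integral.

After averaging over $I$, we obtain the last term of \eqref{bal}, with $a$ replaced by $\tilde a=\sum\pi^-_y\pi^+_z\mathbf 1_{I^\circ}$. Since $|\tilde a-a|\le Cm/\sigma$, the difference is at most
$$
\frac C\ve\int\theta\;\E\Big|\frac mNu_x\Big|\,dx+\frac{Cm}\sigma .
$$
Now $\frac mNu_x=\sum_jk_j\xi_j$, with $|k_j|\le C/m$ and $\sum_jk_j=0$. So this difference is negligible by Lemma \ref{le-loc}(i). The five contributions add up to \eqref{bal}.\eop

\begin{lemma}\label{le-lin}
Let $\psi(t,x)\in\R^S$ satisfy \eqref{class}. Then, up to a negligible error,
$$
\frac d{dt}\E\int\psi\cdot u\,dx=\E\int\big[(\psi_t-\mathcal V\psi_x+\ve\psi_{xx})\cdot u+\psi_x\cdot f(u)\big]dx .
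$$
\end{lemma}

\pf Apply \eqref{env} to the linear function $\int\psi\cdot u\,dx$, and expand $\psi$ using \eqref{class}. Up to $O(m/\sigma)$, the parts $L_1$ and $L_2$ give the terms with $\ve\psi_{xx}$ and $-\mathcal V\psi_x$. The part $L_0$ gives $\int\psi_x\cdot(\varrho_N*\mathcal J)\,dx$, where $\mathcal J$ is the step function with values $\sum_rr\,c_r(\tau_j\omega)(\xi_j-\xi_{j+r})$. Lemma \ref{le-loc}(i) replaces $\varrho_N*\mathcal J$ by $f(u)$.\eop

\subsection{Contraction property}

This subsection is deterministic, and its constants depend only on $f$ and $\mathcal K$. For a Lipschitz function $u:\R\to\U$ put $w=u-U$ and $v=w/U$, and define
\begin{align*}
\mathcal B(u)&=\int_\R\Big[A'\big(q(u;U)-\dot s\,\eta(u|U)\big)+A''\eta(u|U)-A(\log U)'\cdot f(u|U)\Big]dy,\\
\mathcal D(u)&=\int_\R A\sum_pU_p\,\frac{\min\{|v_p'|^2,|v_p'|\}}{\max\{1+v_p,1\}}\,dy .
\end{align*}
The functional $\mathcal D$ is a truncated Fisher information. The truncation allows us to reach it with a bounded $B$ in Lemma \ref{le-bal}.

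\begin{lemma}\label{le-con}
If $\delta$ is small, then with $M=C\delta^{-4}$, every Lipschitz function $u:\R\to\U$ satisfies
$$
\mathcal B(u)-\mathcal D(u)\le M\,Y(u)^2 .
$$
\end{lemma}

\pf Write $\Lambda=\sqrt\delta$, $\langle g\rangle=\int g\,\zeta'dy$ and $n^2=\langle|w|^2\rangle$.

\medskip$\bullet$ \textbf{Reduction to small perturbations.} By \eqref{quad} and \eqref{prof},
$$
|\mathcal B|\le C\Lambda n^2,\qquad Y\ge c\Lambda n^2-C\delta n .
$$
The claim is clear if $|Y|>\delta^2$ or if $\mathcal D\ge\mathcal B$. We may therefore assume that
$$
n\le C\delta^{1/2},\qquad\mathcal D\le C\delta^{3/2},\qquad\text{so that}\qquad \mathsf e^2:=n^2+\mathcal D/\delta\le C\delta^{1/2}.
$$
Since $\zeta'\ge c\delta$ for $|y|\le1/\delta$, some point of this interval has $|v|\le Cn$. Integrate $v_p'$ from that point, separating the sets where $|v_p'|\le1$ and $|v_p'|>1$. This gives
\begin{equation}\label{point}
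|v(y)|\le C\,\mathsf e\,(1+\delta|y|)^{1/2}.
\end{equation}
As $\zeta'\le C\delta e^{-\delta|y|/2}$, we get $\langle|w|^k\rangle\le C_k\mathsf e^k$ for every $k$. By H\"older's inequality,
\begin{equation}\label{mom}
\langle|w|^4\rangle\le n^{3/2}\langle|w|^{10}\rangle^{1/4}\le C\delta^{3/4}\mathsf e^2,\qquad
\langle|w|^3\rangle\le n\langle|w|^4\rangle^{1/2}\le C\min\{\delta^{7/8}\mathsf e,\ \delta^{1/2}\mathsf e^2\}.
\end{equation}

$\bullet$ \textbf{Expansion of $\mathcal B$ and $Y$.} Put
$$
\kappa=\eta''(u_-)(\br,\br),\qquad w_1=\kappa^{-1}\br\cdot v,\qquad w_\perp=w-w_1\br .
$$
Then $\eta''(u_-)(\br,w_\perp)=O(\delta|w|)$. The normalization of $\br$ gives $\eta''(u_-)(\br,f''(u_-)(\br,\br))=\kappa$. Taylor's formula and \eqref{prof} yield
\begin{align*}
\eta(u|U)&=\tfrac\kappa2w_1^2+O\big(|w_\perp|^2+\delta|w|^2+|w|^3\big),\\
q(u;U)-\dot s\,\eta(u|U)&\ge c|w_\perp|^2+\tfrac\kappa3w_1^3-C\big(\delta|w|^2+|w|^4\big),\\
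-(\log U)'\cdot f(u|U)&=\delta\zeta'\big[\kappa w_1^2+O\big(|w||w_\perp|+\delta|w|^2+|w|^3\big)\big],\\
(\log U)'\cdot w&=-2\delta\zeta'\big[\kappa w_1+O(\delta|w|)\big].
\end{align*}
These hold for all $u\in\U$, because all the functions involved are bounded.

In the second line, the quadratic part is $\frac12\eta''(u_-)(w,(f'(u_-)-\lambda_1)w)+O(\delta|w|^2)$. It controls $w_\perp$ because $\lambda_1$ is simple and is the smallest eigenvalue. The cubic coefficient comes from the identity
$$
\frac d{d\varsigma}(q-\lambda_1\eta)(u_-+\varsigma\br;u_-)=\kappa\varsigma^2+O(\varsigma^3),
$$
where $q$ and $\eta$ are the relative quantities and $\lambda_1=\lambda_1(u_-)$. The mixed cubic terms are $O(|w_\perp||w|^2)$ and have been absorbed by Young's inequality.

\medskip$\bullet$ \textbf{Removal of steep and distant parts.} Define $\tilde v$ by $\tilde v(0)=v(0)$ and
$$
\tilde v_p'=v_p'\,\mathbf 1\{|y|\le\delta^{-5/4},\ |v_p'|\le1\},
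$$
and let $\tilde w=\kappa^{-1}\br\cdot\tilde v$. For $|y|\le\delta^{-5/4}$ we have $|v-\tilde v|\le C\mathcal D\le C\delta\mathsf e^2$. Outside this interval we use \eqref{point} and the decay of $\zeta'$. Together these give $\langle|w_1-\tilde w|^3\rangle^{1/3}\le C\delta\mathsf e$. With \eqref{mom} and the expansions above, we obtain
\begin{align}
\mathcal B&\le\kappa\Big\langle\delta\tilde w^2-\frac\Lambda3\tilde w^3\Big\rangle-c\Lambda\langle|w_\perp|^2\rangle+C\delta^{5/4}\mathsf e^2,\label{B}\\
Y&=\kappa\Big\langle\frac\Lambda2\tilde w^2-2\delta\tilde w\Big\rangle+O\big(\Lambda\langle|w_\perp|^2\rangle+\delta^{11/8}\mathsf e\big).\label{Yx}
\end{align}
By \eqref{point}, $|v|\le C\delta^{1/8}$ for $|y|\le\delta^{-5/4}$. The Cauchy--Schwarz inequality gives $\kappa|\tilde w'|^2\le\sum_pu_{-,p}|\tilde v_p'|^2$. Changing variables to $\zeta$ by \eqref{prof}, we get
\begin{equation}\label{D}
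\mathcal D\ge(1-C\delta^{1/8})\,\kappa\delta\int_0^1\zeta(1-\zeta)|\partial_\zeta\tilde w|^2d\zeta .
\end{equation}

$\bullet$ \textbf{Conclusion.} The function $W=-\Lambda\tilde w/(2\delta)$ satisfies $\int_0^1W^2d\zeta\le C_1$, with $C_1$ independent of $\delta$. Fix $\theta$ as in Lemma \ref{le-KV}, and multiply that inequality by $4\kappa\delta^3/\Lambda^2$. For small $\delta$, \eqref{D} gives
$$
\kappa\Big\langle(1+\theta)\delta\tilde w^2-\frac\Lambda3\tilde w^3\Big\rangle\le\Big(1-\frac\theta2\Big)\mathcal D+\frac\kappa{\theta\delta}\Big\langle\frac\Lambda2\tilde w^2-2\delta\tilde w\Big\rangle^2 .
$$
By \eqref{Yx} and $n^2\le C\delta$, the last term is at most $C\delta^{-1}Y^2+C\delta\langle|w_\perp|^2\rangle+C\delta^{7/4}\mathsf e^2$. Inserting this in \eqref{B}, we find
$$
\mathcal B-\mathcal D\le C\delta^{-1}Y^2-c\big(\delta\langle\tilde w^2\rangle+\Lambda\langle|w_\perp|^2\rangle+\mathcal D\big)+C\delta^{5/4}\mathsf e^2 .
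$$
The bracket is at least $c\,\delta\,\mathsf e^2$, so it absorbs the last term when $\delta$ is small.\eop

\subsection{Energy estimates}

It remains to prove Proposition \ref{pr-1}. We treat the band of a $1$-shock. In a band without a shock the same computation applies, with all layer terms equal to zero.

\medskip$\bullet$ \textbf{The comparison function.} Let $u^\flat=u^\circ-u_\pm(t)$ for $\pm x>0$. This function is Lipschitz on the band and vanishes at $x=0$. Let $u^\flat_\ve$ be its mollification in $x$ at scale $\ve$, and put
$$
\bar u(t,x)=U(t,x/\ve)+u^\flat_\ve(t,x),\qquad\ell=\log\bar u,\qquad w=u-\bar u .
$$
For small $\ve$, the values of $\bar u$ lie in a fixed compact subset of the interior of $\U$. We have $\int|\bar u-u^\circ|\,dx\le C\ve$ and $|\bar u-U|\le C(|x|+\ve)$, and $a\ell$ satisfies \eqref{class}. By the profile equation, the residual is
\begin{align*}
\mathcal R&:=\bar u_t+\big(f(\bar u)-\dot s\bar u\big)_x-\ve\bar u_{xx}\\
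&=U_t+\partial_tu^\flat_\ve+(f'(\bar u)-\dot s)\partial_xu^\flat_\ve+\ve^{-1}\big(f'(\bar u)-f'(U)\big)U'-\ve\partial_x^2u^\flat_\ve .
\end{align*}
It is uniformly bounded and converges almost everywhere to $u^\circ_t+(f'(u^\circ)-\dot s)u^\circ_x=0$. Hence $\mathcal R\to0$ in $L^1$ of the band.

Define
$$
\mathcal E(t)=\mathcal H(t)-\E\int a\,\ell\cdot u\,dx .
$$
By \eqref{low} and \eqref{quad},
\begin{equation}\label{coer}
\mathcal E(t)\ge c\,\E\int_{|x|\le2\rho}|w|^2dx-o(1).
\end{equation}
Relative entropy decreases when we pass to marginals, and \eqref{Hw} is a convex combination. Since $\ell(0,\cdot)-\log u^\circ(0,\cdot)\to0$ in $L^1$, it follows that
\begin{equation}\label{init}
\mathcal E(0)\le h+o(1).
\end{equation}

$\bullet$ \textbf{The balance.} Apply Lemma \ref{le-lin} with $\psi=a\ell$, and Lemma \ref{le-bal} with $B=\ve\ell_x+\beta$. The function $\beta$ is chosen below. We use the identities
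$$
q(u)-\ell\cdot f(u)=q(u;\bar u)-\hat G(\bar u),\qquad\hat G(\bar u)_x=\ell_x\cdot f(\bar u),\qquad\ell_x\cdot f'(\bar u)w=\frac{f(\bar u)_x}{\bar u}\cdot w,
$$
which follow from Lemma \ref{le-ent}. We also use
$$
\ell_t\cdot u=\ell_t\cdot w,\qquad\ell_x\cdot u=\ell_x\cdot w,\qquad\ell_{xx}\cdot u=\frac{\bar u_{xx}}{\bar u}\cdot w-\ell_x^2\cdot u .
$$
After an integration by parts in the terms $a_x\hat G(\bar u)$ and $2\ve a_x\ell_x\cdot u$, we obtain, up to a negligible error,
\begin{align}
\frac{d\mathcal E}{dt}\le\ &\E\int\Big[(a_t+\ve a_{xx})\eta(u|\bar u)+a_x\big(q(u;\bar u)-\dot s\,\eta(u|\bar u)\big)-a\ell_x\cdot f(u|\bar u)-a\frac{\mathcal R}{\bar u}\cdot w\Big]dx\notag\\
&+\E\Big[V\int\big(-a_x\eta(u|\bar u)+a\ell_x\cdot w\big)dx\Big]\label{rel}\\
&-\E\int\frac a\ve\sum_p\Big[2\beta_p\big(\ve\partial_xu_p-u_p\,\ve\partial_x\ell_p\big)-u_p\beta_p^2\Big]dx .\notag
\end{align}

Let $y=x/\ve$ and $v(y)=u(\ve y)/U(y)-1$. Choose
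$$
\beta_p=\frac{\max\{-1,\min\{v_p',1\}\}}{\max\{1+v_p,1\}}\,\mathbf 1_{|y|\le K}.
$$
Then $B$ satisfies the hypothesis of Lemma \ref{le-bal}, with $\theta=C(\ve+e^{-c|x|/\ve}+\mathbf 1_{|x|\le K\ve})$. For $|y|\le K$ we have $\ve\partial_xu_p-u_p\ve\partial_x\ell_p=U_pv_p'+o(1)$, and
$$
2\beta_pU_pv_p'-u_p\beta_p^2\ge U_p\,\frac{\min\{|v_p'|^2,|v_p'|\}}{\max\{1+v_p,1\}} .
$$
For $|y|>K$ the function $u_K$ is constant, so this region contributes at most $Ce^{-cK}$ to $\mathcal D(u_K)$. The last line of \eqref{rel} is therefore at most $-\E\mathcal D(u_K)+Ce^{-cK}+o(1)$.

In the first two lines of \eqref{rel} we write
$$
a_x=\ve^{-1}A'+O(1),\qquad\ve a_{xx}=\ve^{-1}A''+O(1),\qquad a\ell_x=\ve^{-1}A(\log U)'+O(1).
$$
Let $\|w\|_2$ be the $L^2$ norm on $|x|\le5\rho$. By \eqref{quad}, the $O(1)$ parts and $a_t$ contribute at most $C\,\E[\|w\|_2^2+|V|\,\|w\|_2]$. The other parts are bounded by $C\ve^{-1}e^{-c|x|/\ve}$. In them, replacing $\bar u$ by $U$ costs $O(\ve)$, and replacing $u$ by $u_K$ costs $O(e^{-cK})$. They then become $\mathcal B(u_K)+VY(u_K)$. The term with $\mathcal R$ is negligible.

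\medskip$\bullet$ \textbf{Conclusion.} By Lemma \ref{le-con} and the choice \eqref{V} of the shift,
$$
VY(u_K)+\mathcal B(u_K)-\mathcal D(u_K)\le-M\,Y(u_K)^2=-\frac{V^2}{4M}.
$$
Young's inequality now gives, up to a negligible error,
$$
\frac{d\mathcal E}{dt}+\frac{\E V^2}{8M}\le C\,\E\|w\|_2^2+Ce^{-cK},
$$
with $C$ and $c$ independent of $K$. Integrate in time, and use \eqref{coer}, \eqref{init} and $\int|\bar u-u^\circ|^2dx\le C\ve$. This proves Proposition \ref{pr-1} and completes the proof of Theorem \ref{thm}.\eop

\end{document}
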